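\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),leftmargin=20pt}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathsf}
\newcommand{\cdrp}{\mathsf{CDRP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
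\newcommand{\norm}[1]{\Vert#1\Vert}

\title[The quenched width of the CDRP]{The quenched width of the continuum directed random polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Das and Zhu proved that the point-to-point continuum directed random polymer ($\cdrp$) of length $T$ is tight on the transversal scale $T^{2/3}$. We determine how much the whole path fluctuates once the noise is fixed. It stays in a tube of width $O(\sqrt T)$ around a curve determined by the noise, and no thinner tube will do. More precisely, the maximal distance $M_T$ between two paths sampled in the same noise satisfies $\Pr(M_T>r)\sim 1-\exp(-\kappa T/r^2)$ for a constant $\kappa\in(0,\infty)$ and all $r=o(T^{2/3})$. In particular $M_T/\sqrt T$ has a Fr\'echet limit. We also identify the limit of the quenched distribution function of $M_T/\sqrt T$ in terms of a Poisson collection of two-level systems. Along the way we bound the increments of the path with the optimal exponent $2/3$, uniformly in $T$.
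\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
A directed polymer carries two kinds of randomness: that of the environment, and the thermal randomness of the path given the environment. In dimension $1+1$ the two together are expected to move a path of length $T$ by $T^{2/3}$.

For the continuum directed random polymer ($\cdrp$) of Alberts, Khanin and Quastel \cite{akq}, Das and Zhu \cite{dz} established this at the level of paths. They proved tightness of the annealed law on the scale $T^{2/3}$, with a modulus of continuity of any exponent below $1/2$. They also showed that the rescaled path converges to a geodesic of the directed landscape \cite{dov}, provided the KPZ sheet converges to the Airy sheet. Wu \cite{wu} then proved that convergence.

The thermal fluctuations are much smaller. At a \emph{single} time the path is within $O(1)$ of a point determined by the noise \cite{dzloc}. Dunlap, Gu and Li \cite{dgl} computed the limit law of the distance between the free endpoints of two replicas, and found that its density decays with exponent $3/2$. For the \emph{whole} path, tightness and one-point localization show that two replicas stay within $o(T^{2/3})$ of each other. We know of no better bound. Full-path localization in the sense of overlap was obtained for lattice models by Bates \cite{bates}, and localization around a backbone under an upper tail conditioning appears in \cite{ghz}.

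The droplet theory of Fisher and Huse \cite{fh} and Hwa and Fisher \cite{hf} suggests what to expect. A stretch of length $\ell$ has a competing route at distance $\ell^{2/3}$, and the free energies of the two routes differ by about $\ell^{1/3}$. This droplet is thermally active when the difference is $O(1)$, which has probability $\ell^{-1/3}$. There are $T/\ell$ such stretches. So the longest active droplet should have length $T^{3/4}$ and width $T^{1/2}$.

We prove this, with the limit law. Our results are as follows.
\begin{enumerate}
\item The maximal distance between two replicas is of order $\sqrt T$ and has a Fr\'echet limit. Its tail is found on the whole range $r=o(T^{2/3})$ (Theorem \ref{t:main}).
\item Its quenched distribution function has a random limit, the one predicted by independent two-level systems with uniformly distributed energy gaps (Theorem \ref{t:quenched}).
\item The rescaled path of \cite{dz} lies within $O(T^{-1/6})$ of a function of the noise, and this rate is optimal (Corollary \ref{c:tube}). On time scales larger than one, the exponent $\frac12-\delta$ for its increments improves to $\frac23$ (Theorem \ref{t:incr}).
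\end{enumerate}

\subsection{The model and the main results}
Let $\xi$ be a space-time white noise. Let $\cZ(x,s;y,t)$ be the fundamental solution of $\partial_t\cZ=\frac12\partial_{yy}\cZ+\cZ\xi$, and put $\cH=\log\cZ$.

\begin{definition}
The polymer measure from $(x,s)$ to $(y,t)$ is the random probability measure on $C([s,t])$ under which the positions at times $t_1<\dots<t_k$ have density
\[
\frac1{\cZ(x,s;y,t)}\prod_{i=0}^k\cZ(x_i,t_i;x_{i+1},t_{i+1}),\qquad (x_0,t_0)=(x,s),\quad (x_{k+1},t_{k+1})=(y,t).
\]
We write $Q$ for the polymer measure from $(0,0)$ to $(0,T)$, and $Q^\otimes$ for a product of copies of $Q$. Given $\xi$, let $V,V'$ be independent samples from $Q$, called replicas, and set
\[
D=V-V',\qquad M_T=\max_{0\le t\le T}|D(t)|.
\]
The symbols $\Pr,\Ex,\norm{\cdot}_p$ refer to the annealed law.
\end{definition}

\begin{theorem}[Maximal distance between replicas]\label{t:main}
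There are constants $C,\kappa\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item For all $T\ge1$ and $r>0$ we have $\Pr(M_T>r)\le CT/r^2$.
\item If $T\to\infty$ and $0<r=r(T)=o(T^{2/3})$, then
\[
\Pr(M_T>r)=(1+o(1))\big(1-e^{-\kappa T/r^2}\big).
\]
In particular $\Pr(M_T\le x\sqrt T)\to e^{-\kappa/x^2}$ for every $x>0$.
\end{enumerate}
\end{theorem}

A two-level system with energy gap $E$ puts two replicas in different states with probability $1/(1+\cosh E)$. This explains the form of the next limit.

\begin{theorem}[Quenched limit]\label{t:quenched}
Fix $x>0$, and let $(E_i)$ be a Poisson process on $(0,\infty)$ with constant intensity $\kappa/x^2$. As $T\to\infty$,
\[
Q^{\otimes}\big(M_T\le x\sqrt T\big)\ \stackrel{d}{\longrightarrow}\ \prod_i\Big(1-\frac1{1+\cosh E_i}\Big).
\]
\end{theorem}

\begin{corollary}[The thinnest tube]\label{c:tube}
Let $\bar V(t)=Q[V(t)]$ be the quenched mean path.
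\begin{enumerate}
\item For all $T\ge1$ and $x>0$ we have $\Pr(\max|V-\bar V|>x\sqrt T)\le C/x^2$.
\item If $\gamma_T$ is any path determined by the noise, then for every $x>0$,
\[
\limsup_{T\to\infty}\Pr\big(\max|V-\gamma_T|\le x\sqrt T\big)\le e^{-\kappa/(8x^2)}.
\]
\end{enumerate}
\end{corollary}

Thus the rescaled path $T^{-2/3}V(T\,\cdot)$ of \cite[Theorem 1.7]{dz} equals $T^{-2/3}\bar V(T\,\cdot)$ up to a uniform error of exact order $T^{-1/6}$. By \cite{dz,wu}, the rescaled mean path therefore converges to the directed geodesic. We also sharpen the increment estimate behind the tightness theorem.

\begin{theorem}[Increments]\label{t:incr}
For each $p\ge1$ there is $C(p)$ such that $\norm{V(t)-V(s)}_p\le C(p)|t-s|^{2/3}$ whenever $s,t\in[0,T]$ and $|t-s|\ge1$.
\end{theorem}

The exponent $2/3$ is optimal, because it is attained by the limiting geodesic. The zero-temperature analogue, with stronger tails, is \cite[Theorem 1.2]{dsv}.

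\begin{remark}
The proof expresses $\kappa$ through the local limit of the directed landscape around a geodesic. We do not obtain a closed formula for it, and we do not treat point-to-line polymers.
\end{remark}

\subsection{Proof ideas}
Two exact properties drive the argument. The first is shear invariance, known in physics as the statistical tilt symmetry \cite{svbo,hf}: tilting $Q$ by a linear functional of the path does not change the annealed law of $D$. The second is that the Gibbs property of the KPZ line ensemble lets one \emph{raise} the free energy profile at no more than the Brownian cost. The second property gives $\Pr(|D(t)|>r)\le Cr^{-1/2}$ and Theorem \ref{t:incr}, with no logarithmic losses. The first then shows that second differences of $D$ at scale $\ell$ have fourth moment $O(\ell^{7/3})$. Chaining yields Theorem \ref{t:main}(a).

For the limit law we must compute the probability of a droplet of length $\ell$ to leading order. This probability is of order $\ell^{-1/3}$, so it is invisible in the directed landscape limit. We average it over a tilt supported in the window of the droplet. As the tilt varies, the limiting geodesic jumps at discrete values, which we call shocks, and each shock contributes an explicit multiple of $\ell^{-1/3}$. The rare event is thereby converted into a typical observable. This observable obeys a law of large numbers by the work of Dauvergne, Sarkar and Vir\'ag \cite{dsv}, from whom we also take the idea of centering a window at a point independent of its noise.

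It remains to show that a droplet does not influence the rest of the path. This needs coalescence in total variation, which does not follow from convergence to the landscape. We derive it by comparison with the jointly invariant measures of \cite{grss}; see \cite{rss} for total variation coalescence in the inverse-gamma polymer. We conclude by decomposing according to the first exceedance, as in classical extreme value theory \cite{ob}.

\subsection*{Outline}
Section \ref{s:tools} lists the known results we use. Section \ref{s:moc} proves Theorems \ref{t:incr} and \ref{t:main}(a). Section \ref{s:coal} treats coalescence, and Section \ref{s:rate} computes the rate of droplets. The limit theorems and Corollary \ref{c:tube} are proved in Section \ref{s:limit}.

\section{Results on the KPZ equation and the directed landscape}\label{s:tools}

The constants $C,c>0$ may change between lines. They never depend on $T$ or on the time scales under discussion. Events are written in sans serif.

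We use the following facts from \cite{akq,ajrs}. The field $\cH$ is continuous, and $\cZ$ satisfies the Chapman--Kolmogorov equations. Given its positions at finitely many times, a polymer consists of independent point-to-point polymers. The field is independent over disjoint time intervals. Its law is invariant under translations, time reversal, and shears:
\begin{equation}\label{e:shear}
\cH(x+vs,s;y+vt,t)+v(y-x)+\tfrac12v^2(t-s)\stackrel{d}{=}\cH(x,s;y,t)\quad\text{as fields.}
\end{equation}
For a function $S$ and intervals $I=[x,x']$, $J=[y,y']$, put
\[
\square S(I,J)=S(x,y)+S(x',y')-S(x,y')-S(x',y).
\]
Total positivity says that $\square S\ge0$ for $S=\cH(\cdot,s;\cdot,t)$. Finally, define
\[
\h_L(x,s;y,t)=L^{-1/3}\big[\cH(L^{2/3}x,Ls;L^{2/3}y,Lt)+\tfrac{L(t-s)}{24}\big].
\]

\begin{proposition}\label{p:kpz}
The following hold.
\begin{enumerate}
\item Uniformly in $L\ge1$, we have $\Pr(|\h_L(0,0;0,1)|>m)\le Ce^{-cm^{3/2}}$, and for each $\e>0$ all moments of
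\[
\sup_{x,y}\ (1+|x|+|y|)^{-\e}\big|\h_L(x,0;y,1)+\tfrac12(x-y)^2\big|
\]
are bounded.
\item For $\alpha<1/2$, all moments of the $\alpha$-H\"older seminorm of $T^{-2/3}V(T\,\cdot)$ on $[0,1]$ are bounded uniformly in $T\ge1$.
\item For $s\ge1$, the function $h=\cH(0,0;\cdot,s)$ can be coupled with a continuous function $h_2$ so that the following holds for each interval $I$. Given $h_2$ and $h$ outside $I$, the law of $h$ on $I$ is that of a Brownian bridge reweighted by $\exp(-\int_Ie^{h_2-h})$.
\item Let $b=L^{1/3}$. Let $B_1,B_2$ be independent two-sided Brownian motions with drifts $-1,1$, independent of $\xi$. Put
\[
\rho_b(x)=\tfrac1b\log\int_{-\infty}^xe^{b(B_2-B_1)},\quad f_1=B_1,\quad f_2=B_1+\rho_b,\quad g_i(y)=\tfrac1b\log\int e^{b[f_i(x)+\h_L(x,0;y,1)]}dx.
\]
Then the increments of $(g_1,g_2)$ have the same joint law as those of $(f_1,f_2)$.
\item As $L\to\infty$, $\h_L$ converges in law, locally uniformly, to the directed landscape $\cL$, normalized here to have parabola $-(x-y)^2/(2(t-s))$.
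\end{enumerate}
\end{proposition}

For (a), the field inside the absolute value is stationary in both variables. The one-point and increment tails of \cite{cg1,cg2,cgh}, recorded in \cite[Proposition 2.2]{dz}, control its supremum on a unit square by Kolmogorov's criterion. One then sums over squares. Part (b) is \cite[Corollary 3.6]{dz}, (c) is \cite[Theorem 2.15]{ch}, (d) is \cite[Theorem 1.1]{grss} after scaling, and (e) is the main theorem of \cite{wu}.

When we apply Skorokhod's representation to (e), we pass to a subsequence and include in the coupling the suprema from (a) for the finitely many time intervals involved. The finite-dimensional polymer densities are then proportional to $e^{bU_b}$, where $U_b$ converges locally uniformly and $U_b(x)\le C'-|x|^2/C'$ for a random $C'$. Laplace's method applies to such densities.

Let $\pi$ be the geodesic of $\cL$ from $(0,0)$ to $(0,1)$. For a window $[t,t+w]\subset(0,1)$, let $X_*$ maximize $\cL(0,0;x,t)+\cL(x,t+w;0,1)$. The \emph{environment} of the window consists of the increments of these two profiles from $X_*$, together with the landscape in the window. All three are centered at $(X_*,t)$ and put in KPZ scaling so that the window has unit length.

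\begin{proposition}\label{p:dl}
The following hold.
\begin{enumerate}
\item Geodesics between fixed points are a.s.\ unique \cite{dov}. Almost surely, any two interior points of any geodesic are joined by a unique geodesic \cite{bhatia,dau}.
\item Almost surely the following holds whenever $\gamma$ is the unique geodesic between its endpoints. Geodesics whose endpoints converge to those of $\gamma$ eventually agree with $\gamma$ on any compact set of interior times \cite[Lemma 3.3]{dsv}.
\item On a compact interval, the law of the increments of $\cL(0,0;\cdot,1)$ has a density with respect to Wiener measure that lies in every $L^p$, $p<\infty$ \cite{chh}.
\item Let $w\to0$ with $t$ in a compact subset of $(0,1)$. Then the environment converges in law to $(B-R,-B-R,\cL')$. Here $B,R,\cL'$ are independent and are, up to scale, a two-sided Brownian motion, a two-sided Bessel-$3$ process and a directed landscape. The rescaled path $\pi-X_*$ in the window is tight. The environments at two fixed distinct times are asymptotically independent \cite[Theorem 1.1 and the discussion after it]{dsv}.
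\end{enumerate}
\end{proposition}

We now record the tilt symmetry. Let $f$ be continuous and piecewise linear on $[0,T]$ with $f(0)=f(T)=0$. Write $\langle f,\gamma\rangle=\int f'd\gamma$, and let $Q_f$ be the probability measure proportional to $e^{\langle f,\gamma\rangle}Q(d\gamma)$. For an interval $I=[s,t]$ put $\nabla_I\gamma=\gamma(\frac{s+t}2)-\frac12(\gamma(s)+\gamma(t))$.

\begin{lemma}[Tilt symmetry]\label{l:tilt}
The random measure $Q_f$ has the same law as the image of $Q$ under $\gamma\mapsto\gamma+f$. Moreover, for $T\ge1$ and $I\subset[0,T]$,
\begin{equation}\label{e:stein}
\Ex(\nabla_ID)^2=\tfrac12|I|,\qquad \Ex(\nabla_ID)^4\le6|I|\,\Ex(\nabla_IV)^2.
\end{equation}
\end{lemma}

\begin{proof}
Take any partition containing the break points of $f$, and apply \eqref{e:shear} independently on each of its intervals. This identifies the finite-dimensional densities and proves the first claim.

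Now $\nabla_I=\langle f,\cdot\rangle$ for a tent function $f$ with $\int f'^2=|I|/4$. Write $X=\nabla_IV$ and $X'=\nabla_IV'$. For $\phi(x)=x$ or $x^3$,
\[
\tfrac{d}{d\theta}Q_{\theta f}[\phi(X)]=\tfrac12Q_{\theta f}^\otimes\big[(\phi(X)-\phi(X'))(X-X')\big].
\]
The expression in brackets equals $(X-X')^2$ in the first case, and is at least $\frac14(X-X')^4$ in the second. Integrate over $[0,\theta]$ and take expectations. The left side becomes $\Ex\phi(X+\theta|I|/4)-\Ex\phi(X)$. On the right, the annealed law of $X-X'$ does not depend on the tilt. Dividing by $\theta$ and letting $\theta\downarrow0$ gives \eqref{e:stein}.
\end{proof}

\section{Increments of the polymer and the tail bound}\label{s:moc}

This section proves Theorem \ref{t:incr} and Theorem \ref{t:main}(a). Both rest on the next two propositions, which we state first and prove in Sections \ref{s:raise} and \ref{s:anchor}.

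\begin{proposition}[Twin peaks]\label{p:twin}
Let $T\ge1$, $0<s<T$, $0<R\le T^{2/3}$ and $a\ge1$. Then
\begin{equation}\label{e:twin}
\Pr\Big(Q\{\gamma:|\gamma(s)-V(s)|>2R\}\ge e^{-a}\Big)\le CaR^{-1/2},
\end{equation}
and consequently
\begin{equation}\label{e:onept}
\Pr(|D(s)|>2R)\le CR^{-1/2}.
\end{equation}
\end{proposition}

\begin{proposition}[Anchors]\label{p:anchor}
Let $0<s<t<T$ and $L=t-s\ge1$. Then $\norm{V(t)-V(s)}_p\le C(p)L^{2/3}$. Moreover, there is a random variable $X_0$, depending only on the noise outside $[s,t]$ and on auxiliary independent randomness, such that
\[
\Pr(|V(t)-X_0|>kL^{2/3})\le Ck^{-1/6}\qquad(k\ge1).
\]
\end{proposition}

We call $X_0$ the \emph{anchor} of $[s,t]$. Theorem \ref{t:incr} follows at once. Intervals touching $0$ or $T$ are covered by Fatou's lemma, or by Proposition \ref{p:kpz}(b) if $L>T/4$.

\begin{proof}[Proof of Theorem \ref{t:main}(a)]
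By Theorem \ref{t:incr} and \eqref{e:stein},
\begin{equation}\label{e:fourth}
\Ex(\nabla_JD)^4\le C|J|^{7/3}\qquad(|J|\ge2).
\end{equation}
Let $D^I$ be the affine function agreeing with $D$ at the ends of $I$. We claim that
\begin{equation}\label{e:chain}
\Ex\max_I|D-D^I|^4\le C|I|^{7/3}\qquad\text{if }|I|\ge\tfrac12\sqrt T.
\end{equation}
Bisect $I$ repeatedly until the pieces are shorter than $2$. The linear interpolations of $D$ at levels $i$ and $i+1$ differ by at most the largest $|\nabla_JD|$ over the $2^i$ pieces $J$ of level $i$. By \eqref{e:fourth}, this has $L^4$ norm at most $C|I|^{7/12}2^{-i/3}$, which is summable in $i$. The last interpolation differs from $D$ by at most the oscillation of $D$ over intervals of length $2$. By Proposition \ref{p:kpz}(b) with $\alpha=7/15$, this has $L^4$ norm at most $CT^{1/5}\le C|I|^{7/12}$. This proves \eqref{e:chain}.

We may assume $r\ge\sqrt T$. Cut $[0,T]$ into $N=\lceil Tr^{-3/2}\rceil$ equal intervals. Their length lies in $[\frac12\sqrt T,r^{3/2}]$. If $M_T>r$, then either $|D|>r/2$ at one of the $N-1$ cut points, or $\max_I|D-D^I|>r/2$ for one of the intervals. If $N>1$ then $r<T^{2/3}$, so \eqref{e:onept} applies. Hence
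\[
\Pr(M_T>r)\le C(N-1)r^{-1/2}+CN(T/N)^{7/3}r^{-4}\le CT/r^2.\qedhere
\]
\end{proof}

\subsection{Raising the profile}\label{s:raise}
In this subsection $\max(1,T/4)\le s<T$. Set $h=\cH(0,0;\cdot,s)$ and $\bar h(x)=h(x)+x^2/(2s)$. The quenched density of $X=V(s)$ is proportional to $e^{h+g}$, where $g=\cH(\cdot,s;0,T)$ is independent of $h$.

Let $\psi\ge0$ be continuous, piecewise linear and compactly supported. For every measurable $G\ge0$ we have
\begin{equation}\label{e:raise}
\Ex\Big[G(h+\psi,g)\exp\Big(-\int\psi'dh-\tfrac12\int\psi'^2\Big)\Big]\le\Ex\, G(h,g).
\end{equation}
Indeed, condition as in Proposition \ref{p:kpz}(c) on an interval containing the support of $\psi$. Apply the Cameron--Martin formula to the bridge, and note that the weight $\exp(-\int e^{h_2-h})$ increases when $\psi$ is added to $h$.

We first control the profile near the polymer. Put
\[
\Omega_\rho(k)=\sup\big\{|\bar h(y)-\bar h(y')|:\ y,y'\in[X-k\rho,X+k\rho],\ |y-y'|\le\rho\big\}.
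\]

\begin{lemma}\label{l:osc}
For $\e>0$, $p\ge1$ and $0<\rho\le T^{2/3}$ we have $\norm{\sup_{k\ge1}k^{-\e}\Omega_\rho(k)}_p\le C(\e,p)\sqrt\rho$.
\end{lemma}

\begin{proof}
We may assume $\e<1/2$. Let $w\le T^{2/3}$ and $x\in w\Z$, and set
\[
N_w(x)=w^{-1/2}\big[\bar h(x-w)-2\bar h(x)+\bar h(x+w)\big].
\]
Take $\psi(y)=w^{-1/2}(w-|y-x|)^+$. Then $\int\psi'^2=2$ and $-\int\psi'dh=N_w(x)-w^{3/2}/s\ge N_w(x)-4$. For $k\ge1$, the quantity $G=Q(|X-x|\le kw)$ increases when $\psi$ is added to $h$. So \eqref{e:raise} gives
\[
\Ex\big[e^{N_w(x)};|X-x|\le kw\big]\le e^5\,\Pr(|X-x|\le kw).
\]
Sum over $x\in w\Z$. The largest value $N^*_w(k)$ of $N_w(x)^+$ over $|x-X|\le kw$ then satisfies $\Ex e^{N_w^*(k)}\le Ck$. In particular $\norm{N^*_w(k)}_p\le Ck^\e$.

For $k\ge2$, let $S_w(k)$ be the largest absolute slope of a chord of $\bar h$ over a cell of the grid $w\Z$ contained in $[X-kw,X+kw]$. Moving one cell to the right across a point $x$ increases the slope by $w^{-1/2}N_w(x)$. Among a cell and its two right neighbours, two consecutive ones form a cell of $2w\Z$. This bounds the slope of the cell from below. The two left neighbours bound it from above in the same way. Therefore
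\[
S_w(k)\le S_{2w}(k)+2w^{-1/2}N^*_w(2k).
\]
Iterate until the mesh $w_0$ lies in $(T^{2/3},2T^{2/3}]$. There Proposition \ref{p:kpz}(a),(b) give $\norm{S_{w_0}(k)}_p\le Cw_0^{-1/2}k^\e$. Hence $\norm{S_w(k)}_p\le Cw^{-1/2}k^\e$ for all $w\le T^{2/3}$.

Dyadic approximation of $y$ and $y'$ gives
\[
\Omega_\rho(k)\le2\sum_{i\ge0}2^{-i}\rho\,S_{2^{-i}\rho}\big(2^i(k+1)\big).
\]
So $\norm{\Omega_\rho(k)}_p\le C\sqrt\rho\,k^\e$. Apply this with $\e/2$ and sum over dyadic $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:twin}]
The claims are trivial for $T\le2$. For $T>2$, time reversal lets us assume $s\ge T/2$. For $x\in R\Z$ put
\[
I_x=[x,x+R),\qquad I_x^+=[x-R,x+2R],\qquad u_x=\log\frac{Q(X\in I_x)}{Q(X\notin I_x^+)}.
\]
Let $\psi_x$ equal $1$ on $I_x$, vanish off $I_x^+$, and be linear in between. Adding $v\psi_x$ to $h$ adds exactly $v$ to $u_x$.

Let $\phi_0(u)=e^u/(1+e^u)$ and $\phi(u)=\frac1a\int_0^a\phi_0(u-v)dv$. Note that
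\[
Q(X\in I_x)\le\phi_0(u_x)\le Q(X\in I_x^+),\qquad 0\le\phi\le\phi_0.
\]
Apply \eqref{e:raise} with $G=\phi(u_x)$ and $\psi=v\psi_x$, and differentiate at $v=0^+$. The tails in Proposition \ref{p:kpz}(a) justify this. We get
\[
\Ex\,\phi'(u_x)\le\Ex\Big[\phi(u_x)\int\psi_x'dh\Big]\le\Ex\Big[\frac{2\Omega_R(3)}R+\frac{2R}s;\ X\in I_x^+\Big].
\]
By Lemma \ref{l:osc} and $R^{3/2}\le T$, it follows that $\sum_x\Ex\,\phi'(u_x)\le CR^{-1/2}$.

We have $\phi'\ge0$ everywhere, and $\phi'(u)=(\phi_0(u)-\phi_0(u-a))/a\ge c\,\phi_0(u)/a$ for $u\le a$. Thus
\[
\sum_x\Pr(X\in I_x,\ u_x\le a)\le CaR^{-1/2}.
\]
On the event in \eqref{e:twin}, the $x$ with $X\in I_x$ satisfies $u_x\le a$. This proves \eqref{e:twin}. Multiplying \eqref{e:twin} by $e^{1-a}$ and summing over integers $a\ge1$ gives \eqref{e:onept}.
\end{proof}

\subsection{Proof of Proposition \ref{p:anchor}}\label{s:anchor}
If $L>T/4$, take $X_0=0$ and use Proposition \ref{p:kpz}(b). Otherwise we may assume $s\ge T/4$ by time reversal. This exchanges the roles of $V(s)$ and $V(t)$, which is harmless once the increment bound is proved. Put $b=L^{1/3}$ and $n=T/L$.

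\medskip\noindent\textbf{Step 1.} Let $h=\cH(0,0;\cdot,s)$ and $g=\cH(\cdot,t;0,T)$. Sample $X_0$ from the probability measure $\mu$ with density proportional to $e^{h+g}$. The triple $(h,g,X_0)$ has the law of the triple $(h,g,X)$ of Section \ref{s:raise} for a polymer of length $T-L$. So Lemma \ref{l:osc} and \eqref{e:twin} apply to it.

Write $V(t)=X_0+b^2z$ and $V(s)=X_0+b^2(z+d)$. By Proposition \ref{p:kpz}(b),
\begin{equation}\label{e:crude}
\norm{z}_q+\norm{d}_q\le C(q)n^{2/3}\qquad\text{for all }q\ge1.
\end{equation}
Let $\hat\mu$ be the measure $\mu$ in the variable $z$. Given $\xi$ and $X_0$, the law of $(d,z)$ is proportional to $e^{bE(d,z)}$ times the product of Lebesgue measure and $\hat\mu$, where
\[
bE(d,z)=h(x)-h(y)+\cH(x,s;y,t)+\tfrac L{24},\qquad x=X_0+b^2(z+d),\quad y=X_0+b^2z.
\]

Fix $\e=1/(48p)$. We claim that there is $\Lambda\ge1$, with all moments bounded uniformly, such that
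\begin{equation}\label{e:E}
\big|E(d,z)+\tfrac12(1+\tfrac Ls)d^2\big|\le A(z)(1+|d|)^{3/2},\qquad A(z)=\Lambda(1+|z|)^\e,
\end{equation}
for all $d$ and all $|z|\le n$. There are three terms to bound.
\begin{itemize}[leftmargin=20pt]
\item Lemma \ref{l:osc} with $\rho=b^2$ bounds $\bar h(x)-\bar h(y)$.
\item Proposition \ref{p:kpz}(a) bounds the $\cH$ term, because $X_0$ is independent of the noise in $[s,t]$.
\item The remaining parabola contributes $-Ld^2/(2s)-d\,by/s$ to $E$. For $|z|\le n$ we have $|by/s|\le4(1+|X_0|T^{-2/3})$.
\end{itemize}

By \eqref{e:E} and Young's inequality, $E\le CA^4-d^2/4$ for all $d$, and $E\ge-CA^4$ for $|d|\le1$. Let $I(z)$ be the integral of $e^{bE(d,z)}$ over $d\in\R$. It follows that, for $|z|\le n$,
\begin{equation}\label{e:I}
|\log I(z)|\le CbA(z)^4,\qquad \Ex\big[|d|^p\,\big|\,\xi,X_0,z\big]\le CA(z)^{2p}.
\end{equation}

\medskip\noindent\textbf{Step 2.} Let $1\le k\le n$. Use \eqref{e:twin} with $2R=k^{2/3}b^2$ and $a=bk^{1/6}$. Outside an event of probability $Ck^{-1/6}$ we have $\hat\mu(|z|>k)\le e^{-bk^{1/6}}$. The conditional law of $z$ is proportional to $I(z)\hat\mu(dz)$. So outside this event \eqref{e:I} gives
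\[
Q\big(k<|z|\le\min(2k,n)\big)\le2\exp\big(-bk^{1/6}+Cb\Lambda^4k^{1/12}\big).
\]
The moments of $\Lambda$ now give $\Pr(k<|z|\le\min(2k,n))\le Ck^{-1/6}$. Sum over dyadic $k$, and use \eqref{e:crude} for $|z|>n$. This yields $\Pr(|z|>k)\le Ck^{-1/6}$ for all $k\ge1$.

Since $4p\e<1/6$, the Cauchy--Schwarz inequality and \eqref{e:I} give $\Ex[|d|^p;|z|\le n]\le C$. By \eqref{e:crude} with $q$ large,
\[
\Ex[|d|^p;|z|>n]\le Cn^{2p/3}\,\Pr(|z|>n)^{1/2}\le C.\tag*{\qed}
\]

\section{Coalescence in total variation}\label{s:coal}

We show that a long stretch of the polymer is nearly independent of its distant past. The key point is that if $\square\h_L$ is small on the KPZ scale, then it is small even after multiplication by $L^{1/3}$.

\begin{lemma}\label{l:rigid}
Let $S_L=\h_L(\cdot,0;\cdot,1)$ and $b=L^{1/3}$. Let $I,I',J$ be nondegenerate compact intervals with $I$ in the interior of $I'$, and let $\theta>0$. Then
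\[
\lim_{\eta\downarrow0}\limsup_{L\to\infty}\Pr\big(\square S_L(I',J)\le\eta,\ b\,\square S_L(I,J)>\theta\big)=0.
\]
\end{lemma}

\begin{proof}
We use the notation of Proposition \ref{p:kpz}(d), with $W=B_2-B_1$ and $J=[y,y']$.

\medskip\noindent\textbf{Step 1.} Let $\Delta_b$ be the increment of $g_2-g_1$ across $J$. It has the law of $\rho_b(y')-\rho_b(y)$. As $b\to\infty$, $\rho_b$ converges locally uniformly to the running maximum $\rho_\infty$ of $W$. If $\rho_\infty(y')=\rho_\infty(y)$, then a.s.\ $\max_JW<\rho_\infty(y)$, and so $b(\rho_b(y')-\rho_b(y))\to0$. Hence
\begin{equation}\label{e:horizon}
\limsup_{b\to\infty}\Pr(\Delta_b\le2\eta,\ b\Delta_b>\theta/2)\le\Pr\big(0<\rho_\infty(y')-\rho_\infty(y)\le2\eta\big).
\end{equation}
The right side tends to $0$ as $\eta\downarrow0$.

\medskip\noindent\textbf{Step 2.} Let $I_1,I_2$ be the closures of the left and right components of $I'\setminus I$. Let $\m E_m$ be the event that $S_L\ge-m$ on $I'\times J$ and $S_L(x,\cdot)\le m-x^2/4$ on $J$ for all $x$. Its probability tends to $1$ as $m\to\infty$, uniformly in $L$. Put $f_1^\infty=B_1$ and $f_2^\infty=B_1+\rho_\infty$, and define
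\[
\m B=\Big\{\max_{I_i}f_i^\infty>2m+1+\sup_{x\notin I_i}\big(f_i^\infty(x)-x^2/4\big)\ \text{ for }i=1,2\Big\}.
\]

We claim that $\Pr(\m B)>0$. Let $\phi_i$ be a tent function of height one supported in $I_i$. Let $\psi$ be $0$ to the left of $I$, $1$ to the right of $I$, and linear on $I$. Add $N\phi_1+\frac N2\phi_2$ to $B_1$, and add $2N\psi$ to $W$. Then $f_1^\infty$ gains $N$ at a point of $I_1$, and at most $N/2$ outside $I_1$. Also $f_2^\infty$ gains $5N/2-O(1)$ at a point of $I_2$, and at most $2N$ outside $I_2$. So the shifted pair lies in $\m B$ with probability at least $1/2$ when $N$ is large. The event $\m B$ depends only on increments, and the claim follows from the Cameron--Martin theorem.

\medskip\noindent\textbf{Step 3.} Almost surely $f_1$ and $f_2$ are bounded above by a function of linear growth, uniformly in $b\ge1$. Hence, on $\m B\cap\m E_m$, restricting the integral that defines $g_i$ to $I_i$ changes $g_i$ on $J$ by $o(1/b)$. This error is bounded in terms of $B_1,B_2$ and $b$ alone.

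By total positivity, $x\mapsto S_L(x,y')-S_L(x,y)$ is nondecreasing. Up to $o(1/b)$, the increment $g_i(y')-g_i(y)$ lies between the values of this function at the two ends of $I_i$. So on $\m B\cap\m E_m$,
\[
\square S_L(I,J)-o(1/b)\le\Delta_b\le\square S_L(I',J)+o(1/b).
\]
Since $\m B$ is independent of $S_L$, the product
\[
\Pr(\m B)\limsup_{L\to\infty}\Pr\big(\m E_m,\ \square S_L(I',J)\le\eta,\ b\,\square S_L(I,J)>\theta\big)
\]
is at most the left side of \eqref{e:horizon}. Let $\eta\downarrow0$, and then $m\to\infty$.
\end{proof}

Now let $s_i=s_0+iL$ for $0\le i\le5$, with $0<s_0$ and $s_5<T$. Let $X_0$ be the anchor of $[s_0,s_5]$. For a path $\gamma$ put $z_i(\gamma)=L^{-2/3}(\gamma(s_i)-X_0)$. Let $Q^{p,q}$ be the polymer measure from $(X_0+pL^{2/3},s_1)$ to $(X_0+qL^{2/3},s_4)$.

\begin{proposition}[Cutting out a stretch]\label{p:cut}
Consider a sequence of such configurations with $L\to\infty$, and let $\e\in(0,1)$. There are a subsequence, a finite set $\mathcal P\subset\R^2$ and $c>0$ such that, along the subsequence, the following holds with probability at least $1-\e$. There are $(p,q)\in\mathcal P$ and intervals $J_1,\dots,J_4$ for which the sets of paths
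\[
\m A=\{z_i\in J_i,\ 1\le i\le4\},\qquad \m A'=\{z_2\in J_2,\ z_3\in J_3\}
\]
have these two properties.
\begin{enumerate}
\item $Q(\m A^c)+Q^{p,q}(\m A'^c)\le e^{-cL^{1/3}}$.
\item Under $Q(\cdot\mid\m A)$, the pair $(V|_{[0,s_1]},V|_{[s_2,s_3]})$ has a density with values in $[e^{-\e},e^\e]$ with respect to a product measure. The first factor is the marginal of $Q(\cdot\mid\m A)$ on $[0,s_1]$, and the second is the marginal of $Q^{p,q}(\cdot\mid\m A')$ on $[s_2,s_3]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Center the field at $(X_0,s_0)$, and let $b=L^{1/3}$. The rescaled field on the time interval $[0,5]$ has the law of $\h_L$, and we denote it by $\h_L$.

\medskip\noindent\textbf{Step 1.} By Proposition \ref{p:anchor} the variables $z_i(V)$ are tight. Pass to a subsequence and a coupling in which $\h_L\to\cL$ and $z_i(V)\to\zeta_i$ almost surely. Given the noise and $z_0,z_5$, the density of $(z_1,\dots,z_4)$ is
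\[
b^8\exp\Big(b\Big[\sum_{i=0}^4\h_L(z_i,i;z_{i+1},i+1)-\h_L(z_0,0;z_5,5)\Big]\Big).
\]
For each $\eta>0$, the probability that these points lie in a given bounded set and the bracket is below $-\eta$ tends to zero. Therefore $\sum_i\cL(\zeta_i,i;\zeta_{i+1},i+1)=\cL(\zeta_0,0;\zeta_5,5)$. So the points $(\zeta_i,i)$ lie on one geodesic, and those with $1\le i\le4$ are interior to it.

By Proposition \ref{p:dl}(a),(b), all geodesics from near $(\zeta_1,1)$ to near $(\zeta_2,2)$ share a point. The same is true for $\zeta_3$ and $\zeta_4$. Hence there are a.s.\ rational intervals $J_i,J_i'$, with $\zeta_i$ interior to $J_i$ and $J_i$ interior to $J_i'$, such that
\[
\square\cL(\cdot,1;\cdot,2)(J_1',J_2)=\square\cL(\cdot,3;\cdot,4)(J_3',J_4)=0.
\]
For the same reason there are rationals $p\in J_1$ and $q\in J_4$ such that every geodesic from $(p,1)$ to $(q,4)$ passes through $(\zeta_2,2)$ and $(\zeta_3,3)$.

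There are only countably many choices. So we can fix a finite list of them and $\delta\in(0,1)$ such that, with probability at least $1-\e/2$, some choice in the list works and has $\operatorname{dist}(\zeta_i,\partial J_i)>2\delta$ for $1\le i\le4$. We argue on this event.

\medskip\noindent\textbf{Step 2.} Apply \eqref{e:twin} with $2R=\delta b^2$ and $a=cb$. For large $L$ it gives $Q(\m A^c)\le4e^{-cb}$, outside an event of probability at most $Cc\delta^{-1/2}+o(1)$. By Laplace's method $Q^{p,q}(\m A'^c)\le e^{-cb}$, outside an event whose probability is small when $c$ is small. This gives (a), after decreasing $c$.

By Lemma \ref{l:rigid}, the quantities $b\,\square\h_L(\cdot,1;\cdot,2)(J_1,J_2)$ and $b\,\square\h_L(\cdot,3;\cdot,4)(J_3,J_4)$ tend to zero in probability on our event. By total positivity, uniformly for $z_i\in J_i$,
\begin{align*}
b\,\h_L(z_1,1;z_2,2)&=\alpha_1(z_1)+b\,\h_L(p,1;z_2,2)+o(1),\\
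b\,\h_L(z_3,3;z_4,4)&=b\,\h_L(z_3,3;q,4)+\alpha_4(z_4)+o(1),
\end{align*}
for some functions $\alpha_1,\alpha_4$. So under $Q(\cdot\mid\m A)$ the density of $(z_1,z_2,z_3)$ is, up to a factor $e^{o(1)}$, a function of $z_1$ times the density of $(z_2,z_3)$ under $Q^{p,q}(\cdot\mid\m A')$. Given these positions, the two pieces of the path are independent point-to-point polymers. This gives (b).
\end{proof}

\section{The rate of droplets}\label{s:rate}

Fix integers $A\ge2$ and $k\ge1$. We take $k$ independent pairs of replicas, with differences $D^1,\dots,D^k$. For a scale $\ell\ge1$ and an integer $j$, put $\beta=\ell^{1/3}$ and
\[
V_j=\big(\ell^{-2/3}V((j+i)\ell)\big)_{-A\le i\le0}\in\R^{A+1}.
\]
Define $D_j^a$ in the same way, and let $D_j=(D_j^1,\dots,D_j^k)$. For $e\in\R^{A+1}$ and $-A<i<0$, write $\nabla_ie=e(i)-\frac12(e(i-1)+e(i+1))$.

\begin{definition}
A \emph{test function} is a bounded continuous $F:(\R^{A+1})^k\to[0,\infty)$ such that, for some $\delta>0$, we have $F(e^1,\dots,e^k)=0$ whenever $|\nabla_ie^a|<\delta$ for all $i$ and $a$. We associate with it a test function of a single path,
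\[
F^\flat(e)=\frac12\int_0^1\Ex_p\big[F(\sigma_1e,\dots,\sigma_ke)\big]\frac{dp}{p(1-p)}.
\]
Under $\Ex_p$ the $\sigma_a$ are independent. They take each of the values $\pm1$ with probability $p(1-p)$, and are $0$ otherwise.
\end{definition}

The goal of this section is the following estimate. It gives the rate of droplets and shows that they are independent of the past.

\begin{proposition}\label{p:palm}
For each test function $F$ there is $\nu(F)\in[0,\infty)$ such that
\[
\lim_{K\to\infty}\limsup_{\ell\to\infty}\sup_{T,j_0,\Phi}\bigg|\frac\beta K\sum_{j=j_0}^{j_0+K-1}\Ex[F(D_j)\Phi]-\nu(F)\,\Ex\Phi\bigg|=0.
\]
The supremum is over all $T$, all integers $2K<j_0<T/\ell-3K$, and all $[0,1]$-valued measurable functions $\Phi$ of the replicas restricted to $[0,(j_0-K)\ell]$. Moreover $\nu(F)=\nu(F^\flat)$.
\end{proposition}

Taking $\Phi=1$ shows that $\nu$ is additive and monotone. By a partition of unity, it suffices to treat the case where $F=0$ whenever $\max_a|\nabla e^a|<\delta$, for a single second difference $\nabla=\nabla_{i_0}$. We assume this for the rest of the section.

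For given $j$, let $Q_u$ be the probability measure proportional to $e^{u\beta\nabla V_j}Q$, and set
\[
Y_j(\Phi)=\beta\int_0^1Q_u^\otimes[F(D_j)\Phi]\,du,\qquad Y_j=Y_j(1).
\]
By Lemma \ref{l:tilt}, $Q_u$ is in law a shift of $Q$. The shift is supported in $[(j-A)\ell,j\ell]$ and adds $u/2$ to $\nabla V_j$. It does not change the differences of replicas. So if $\Phi$ depends only on times before $(j-A)\ell$, then
\begin{equation}\label{e:palmid}
\beta\,\Ex[F(D_j)\Phi]=\Ex\,Y_j(\Phi).
\end{equation}
We have $F\le C\sum_a(\nabla e^a)^2$, and $\beta\operatorname{Var}_{Q_u}(\nabla V_j)=\frac d{du}Q_u[\nabla V_j]$. With Theorem \ref{t:incr} this gives
\begin{equation}\label{e:L2}
Y_j\le C\big(Q_1[\nabla V_j]-Q_0[\nabla V_j]\big),\qquad\norm{Y_j}_2\le C.
\end{equation}

\subsection{Shocks}
In this subsection $T=N\ell$, where $N$ is a fixed integer and $A<j<N$. For $x\in\R^{A+1}$ put
\[
U(x)=\cL(0,0;x(-A),j-A)+\sum_{i=1-A}^{0}\cL\big(x(i-1),j+i-1;x(i),j+i\big)+\cL(x(0),j;0,N).
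\]
Let $\cM(u)$ be the compact set of maximizers of $U+u\nabla$. The values of $\nabla$ on $\cM(u)$ are nondecreasing in $u$. Call $u$ a \emph{shock} if $\nabla$ is not constant on $\cM(u)$.

The landscape satisfies \eqref{e:shear}. So, as in Lemma \ref{l:tilt}, adding a linear form to $U$ has the same effect in law as translating the argument and adding a constant. In particular $\cM(u)$ is a.s.\ a single point for each fixed $u$.

\begin{lemma}\label{l:two}
Almost surely, $\cM(u)$ has exactly two points at every shock $u\in[0,1]$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Fix $i$, and consider the convex function $(u,v)\mapsto\max_x[U(x)+u\nabla x+vx(i)]$. Its subdifferentials at distinct points have disjoint interiors. So only countably many of them have nonempty interior. The probability that one of these lies above a given $v$ does not depend on $v$, by the shear symmetry. By Fubini's theorem it is zero.

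Taking $v=0$, we find that a.s., for all $u$, the points $(\nabla x,x(i))$ with $x\in\cM(u)$ are collinear. At a shock, every coordinate is therefore an affine function of $\nabla x$ on $\cM(u)$. Hence some coordinate is injective on $\cM(u)$.

\medskip\noindent\textbf{Step 2.} It remains to show that no coordinate $x(i)$ takes three values on $\cM(u)$. Fix disjoint compact rational intervals $I_1,I_2,I_3$. Let $m_l(u)$ be the maximum of $U+u\nabla$ subject to $x(i)\in I_l$, and let $\omega(u)=\max_lm_l(u)-\min_lm_l(u)$.

By the shear symmetry, the differences of the $m_l(u)$ have the law of the differences of the maxima of
\[
y\mapsto\cL(0,0;y,j+i)+\cL(y,j+i;0,N)
\]
over a common translate of the three intervals. For a Brownian motion these two differences have a bounded joint density, because of the increments across the two gaps. Proposition \ref{p:dl}(c) and H\"older's inequality give $\Pr(\omega(u)\le\e)\le C\e^{3/2}$, uniformly for $u\in[-1,2]$. By Fatou's lemma,
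\[
\liminf_{\e\downarrow0}\e^{-1}\operatorname{Leb}\{u\in[-1,2]:\omega(u)\le\e\}=0\quad\text{a.s.}
\]
The $m_l$ are finite and convex, so $\omega$ is locally Lipschitz. Hence $\omega$ has no zero in $[0,1]$.
\end{proof}

At a shock $u$, write $\cM(u)=\{x^-,x^+\}$ with $\nabla x^+>\nabla x^-$, and put $e_u=x^+-x^-$. Define
\begin{equation}\label{e:Y}
\cY_j^N=\sum_{\text{shocks }u\in(0,1)}\frac{2F^\flat(e_u)}{\nabla e_u}.
\end{equation}
Only shocks with $\nabla e_u\ge\delta$ contribute, and there are finitely many of them. Since $(F^\flat)^\flat=F^\flat$, the sum is unchanged if $F$ is replaced by $F^\flat$.

\begin{lemma}\label{l:conv}
For $T=N\ell$ and $\ell\to\infty$, the variables $Y_j$ converge jointly in law to the $\cY_j^N$.
\end{lemma}

\begin{proof}
Use Skorokhod's representation. The density of $V_j$ under $Q_u$ is proportional to $e^{\beta(U_\beta+u\nabla)}$, where $U_\beta\to U$. Consider a compact set of values of $u$ that contains no shock with $\nabla e_u\ge\delta$. Uniformly on this set, it is exponentially unlikely in $\beta$ that two replicas have values of $\nabla$ differing by $\delta$ or more. Such $u$ contribute $o(1)$ to $Y_j$. Almost surely $0$ and $1$ are not shocks.

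Now let $u_*\in(0,1)$ be one of the remaining shocks. Let $B^\pm$ be balls of small radius $\eta$ around $x^\pm$. For small $\e$, the set $\cM(u)$ is interior to $B^+\cup B^-$ for $|u-u_*|\le\e$, and $\cM(u_*\pm\e)\subset B^\pm$. So we may condition $Q_u$ on $B^+\cup B^-$, with an exponentially small error. The function $p(u)=Q_u(B^+\mid B^+\cup B^-)$ increases from $o(1)$ to $1-o(1)$ on $[u_*-\e,u_*+\e]$, and
\[
p'(u)=\beta\,p(u)(1-p(u))\big(\nabla e_{u_*}+O(\eta)\big).
\]
Each $D_j^a$ is within $O(\eta)$ of $\sigma_ae_{u_*}$, where the $\sigma_a$ are distributed as under $\Ex_{p(u)}$. Also $F$ vanishes when all $\sigma_a=0$. Change variables from $u$ to $p$. The contribution of this interval to $Y_j$ is $2F^\flat(e_{u_*})/\nabla e_{u_*}$, up to an error that vanishes as $\ell\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{lemma}\label{l:lln}
There is a constant $\nu(F)$ such that $\frac1K\sum_{j=K}^{2K-1}\cY_j^{3K}\to\nu(F)$ in $L^1$ as $K\to\infty$.
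\end{lemma}

\begin{proof}
Let $N=3K$. By \eqref{e:L2} and Lemma \ref{l:conv}, the variables $\cY_j^N$ are bounded in $L^2$. After scaling time by $1/N$, the variable $\cY_j^N$ is a function of the environment of the window $[j-A,j]$, and this function does not depend on $j$ or $N$.

\medskip\noindent\textbf{Step 1: truncation.} Let $x^{(0)},x^{(1)}$ be the points of $\cM(0),\cM(1)$. Put $\Gamma=\nabla x^{(1)}-\nabla x^{(0)}\ge0$. By the shear symmetry $\Ex\Gamma=1/2$. Every $x\in\cM(u)$ with $u\in[0,1]$ satisfies $U(x)\ge\max U-\Gamma$.

Let $\ell\to\infty$ in \eqref{e:twin}, with $R\ell^{2/3}$ and $a\beta$ in place of $R$ and $a$. For $R\le N^{2/3}$ and $a>0$ this gives
\[
\Pr\big(\text{some $x$ has }U(x)>\max U-a\text{ and }|x(i)-x^{(0)}(i)|>3R\big)\le CaR^{-1/2}.
\]
By Proposition \ref{p:dl}(d), $x^{(0)}-X_*$ is tight. So, with high probability, all the sets $\cM(u)$ with $u\in[0,1]$ lie in a cube of large fixed radius $M$ around $X_*$.

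Define $\cY^{N,M}_j$ as in \eqref{e:Y}, but maximize over this cube only and truncate the sum at $M$. Set it to zero if the sum is not defined. Then
\[
\lim_{M\to\infty}\limsup_{K\to\infty}\max_{K\le j<2K}\Ex|\cY^N_j-\cY_j^{N,M}|=0.
\]
It therefore suffices to prove that the averages of $\phi(\mathcal E_j)$ converge in $L^1$ to a constant. Here $\mathcal E_j$ is the environment restricted to a fixed compact set, and $\phi$ is bounded and measurable.

\medskip\noindent\textbf{Step 2: reduction to continuous $\phi$.} Let $\Pr_\infty$ be the limit law of $\mathcal E_j$, and work in the scaling where the geodesic has length one. By Proposition \ref{p:dl}(c), the two profiles on $[-m,m]$ have a density bounded in $L^2$ with respect to two independent Brownian motions, uniformly in $K\le j<2K$.

The sum and the difference of these Brownian motions are independent. Seen from its maximum, the sum has an $L^2$ density with respect to minus a two-sided Bessel-$3$ process \cite[Theorem 2.15]{dsv}. The landscape in the window is independent of the profiles and has a fixed law. Two applications of the Cauchy--Schwarz inequality give, for large $K$ and every measurable $\m E$,
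\[
\Pr(\mathcal E_j\in\m E)\le\Pr(|X_*|>m-1)+C(m)\,\Pr_\infty(\m E)^{1/4}.
\]
The first term is uniformly small for large $m$. By Lusin's theorem we may assume that $\phi$ is continuous.

\medskip\noindent\textbf{Step 3: the second moment.} Fix $\frac13<t<t'<\frac23$, and let $j=\lfloor tN\rfloor$ and $j'=\lfloor t'N\rfloor$. Apply the affine change of time, with the matching KPZ scaling, that makes the two windows start exactly at $t$ and $t'$. The endpoints of the geodesic now converge to $(0,0)$ and $(0,1)$.

By Proposition \ref{p:dl}(b), for large $N$, replacing the endpoints by these limits changes the profiles near $\pi(t)$ and $\pi(t')$ only by additive constants. The maximizers $X_*$ converge to $\pi(t)$ and $\pi(t')$. So the replacement leaves $\mathcal E_j$ and $\mathcal E_{j'}$ unchanged with probability tending to one.

Proposition \ref{p:dl}(d) now shows that $(\mathcal E_j,\mathcal E_{j'})$ converges in law to $\Pr_\infty\otimes\Pr_\infty$. Integrating over $t$ and $t'$, we find that the average of $\phi(\mathcal E_j)$ converges in $L^2$ to $\int\phi\,d\Pr_\infty$.
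\end{proof}

\subsection{Proof of Proposition \ref{p:palm}}
Take $\nu(F)$ from Lemma \ref{l:lln}. By \eqref{e:Y}, $\nu(F)=\nu(F^\flat)$.

Suppose the limit is not zero. Then the error stays above some $\e_0>0$ along a sequence of $(K,\ell,T,j_0,\Phi)$ with $K\to\infty$, in which $\ell$ may be taken as large as we like given $K$. By Lemmas \ref{l:conv} and \ref{l:lln} and \eqref{e:L2}, we may thus assume that
\begin{equation}\label{e:p2p}
\frac1K\sum_{j=K}^{2K-1}Y_j\to\nu(F)\quad\text{in $L^1$, for the polymer of length }3K\ell.
\end{equation}

Apply Proposition \ref{p:cut} with $L=K\ell$ and $s_2=j_0\ell$. Call its event $\m G$. Let $Y_j^{p,q}$ be defined like $Y_j$, with $Q^{p,q}$ in place of $Q$. The anchor is independent of the noise in $[s_1,s_4]$. By translation and shear invariance, for each fixed $(p,q)\in\mathcal P$ the $Y_j^{p,q}$ satisfy \eqref{e:L2} and the analogue of \eqref{e:p2p}.

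By \eqref{e:L2} we may discard the first $A$ values of $j$. For the remaining ones, both the tilt and $F(D_j)$ involve only times in $[s_2,s_3]$.

We check that $\m A$ remains likely after tilting. By the Cauchy--Schwarz inequality and the convexity of $u\mapsto\log Q[e^{u\beta\nabla V_j}]$, for $u\in[0,1]$,
\[
Q_u(\m A^c)\le Q(\m A^c)^{1/2}e^{\beta w_j/2},\qquad w_j=Q_2[\nabla V_j]-Q_0[\nabla V_j]\ge0.
\]
Here $\Ex w_j=1$, while $Q(\m A^c)\le e^{-cK^{1/3}\beta}$ on $\m G$. The same estimate applies to each $Q^{p,q}$. So there are events $\m G_j\subset\m G$, with $\max_j\Pr(\m G\setminus\m G_j)\to0$, on which
\[
\sup_{0\le u\le1}\big[Q_u(\m A^c)+Q_u^{p,q}(\m A'^c)\big]\le2e^{-cK^{1/3}\beta/4}=o(1/\beta).
\]

The tilt depends only on the path on $[s_2,s_3]$. So the factorization in Proposition \ref{p:cut}(b) persists under it, with $2\e$ in place of $\e$ and with the same first factor. On $\m G_j$ we obtain
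\[
\big|Y_j(\Phi)-Y_j^{p,q}\,Q^\otimes[\Phi]\big|\le\big(C\e+o(1)\big)Y_j^{p,q}+o(1).
\]
By \eqref{e:L2}, the complement of $\m G_j$ contributes at most $C\sqrt\e+o(1)$ to $\Ex Y_j(\Phi)$. Average over $j$, and use \eqref{e:palmid} together with \eqref{e:p2p} for each of the finitely many $(p,q)$. The error in the proposition is then at most $C\sqrt\e+o(1)$, with $C$ independent of $\e$. For small $\e$ this is a contradiction.\qed

\section{Proofs of the limit theorems}\label{s:limit}

\subsection{The first exceedance}
Let $\chi:\R\to[0,1]$ be even, Lipschitz, compactly supported, and equal to $1$ on $[-1,1]$. For $y\in\R^k$ write $\chi(y)=\prod_a\chi(y_a)$. For $0\le j\le n:=\lfloor T/\ell\rfloor$ put
\[
\chi_j=\prod_{a=1}^k\chi\big(\ell^{-2/3}D^a(j\ell)\big),\qquad G_j=\prod_{i=0}^j\chi_i,\qquad q_j=\Ex G_j.
\]
Set $\chi_j=1$ for $j<0$. In this section constants may depend on $k$. By \eqref{e:onept},
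\begin{equation}\label{e:chi}
\Pr(\chi_j<1)\le C/\beta,\qquad 0\le q_{j-1}-q_j\le C/\beta.
\end{equation}

\begin{lemma}\label{l:first}
There is $\nu^{(k)}_\chi\in[0,\infty)$ with the following property. If $\ell\to\infty$ and $n\to\infty$ with $n/\beta$ bounded, then
\[
q_n=\exp\big(-\nu_\chi^{(k)}n/\beta\big)+o(n/\beta).
\]
Moreover $\nu_\chi^{(k)}=\sum_{a=1}^kw_{k,a}\,\nu^{(1)}_{\chi^a}$, where
\[
w_{k,a}=\frac12\int_0^1\binom ka\big(2p(1-p)\big)^a\big(1-2p(1-p)\big)^{k-a}\frac{dp}{p(1-p)}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: test functions.} For $\e>0$ put
\[
F_A(e)=\big(1-\chi(e(0))\big)\prod_{i=1}^A\chi(e(-i)),\qquad F_{A,\e}=(F_A-2\e)^+.
\]
We claim that $F_{A,\e}$ is a test function when $A$ is large. Suppose that all $e^a$ are affine and $F_A(e)\ge\e$. Then $e(-1)$ and $e(-A)$ lie in the support of $\chi$, so the slopes are $O(1/A)$. Since $\chi(e(0))\le1-\e$, we get $\chi(e(-i))\le1-\e/2$ for $i\le c\e A$. This forces $F_A(e)<\e$ for large $A$, a contradiction. So $F_A<\e$ on affine tuples. As $F_A$ is Lipschitz, the claim follows.

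The numbers $\nu(F_{A,\e})$ are decreasing in both $A$ and $\e$, and are bounded by \eqref{e:chi}. Define
\[
\nu_\chi^{(k)}=\lim_{\e\downarrow0}\lim_{A\to\infty}\nu(F_{A,\e}).
\]
If exactly $a$ of the $\sigma$'s are nonzero, then $F_{A,\e}(\sigma_1e,\dots,\sigma_ke)$ is the corresponding function for $k=1$ and the cutoff $\chi^a$. So $\nu(F)=\nu(F^\flat)$ gives the formula for $\nu^{(k)}_\chi$. By \eqref{e:chi} we also have
\begin{equation}\label{e:FA}
0\le\beta\,\Ex\big[F_A(D_j)-F_{A,\e}(D_j)\big]\le C\e.
\end{equation}

Below we split the indices $j$ into groups of a fixed number of consecutive integers. Proposition \ref{p:palm} covers all but a bounded number of indices. By \eqref{e:chi} these contribute $O(1)=o(n)$ to each sum, and we omit them.

\medskip\noindent\textbf{Step 2: droplets do not cluster.} Fix $\e$. Choose $A_0$ such that $F_{A_0,\e}$ is a test function. Then choose $K_0$ such that, for this function, the $\limsup$ in Proposition \ref{p:palm} at $K=K_0$ is below $\e$. Let $K>A\ge\max(A_0,2K_0)$, and put
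\[
\m C_j=\{\chi_i<1\text{ for some }j-2K\le i<j-A\}.
\]
For a group of $K_0$ indices starting at $j_0$, let $\Phi$ be the indicator that $\chi_i<1$ for some $j_0-2K\le i\le j_0-K_0$. Then $\Phi\ge\ind_{\m C_j}$ for $j$ in the group, and $\Ex\Phi\le CK/\beta\to0$. Using $F_A\le F_{A_0}$, \eqref{e:FA} and Proposition \ref{p:palm}, we get
\begin{equation}\label{e:nocluster}
\limsup\ \frac\beta n\sum_j\Ex[F_A(D_j);\m C_j]\le C\e.
\end{equation}

\medskip\noindent\textbf{Step 3.} Now use groups of $K$ indices. For $j$ in the group starting at $j_0$,
\[
0\le F_A(D_j)\,G_{j_0-K}-(G_{j-1}-G_j)\le F_A(D_j)\ind_{\m C_j}.
\]
Apply Proposition \ref{p:palm} to $F_{A,\e}$ with $\Phi=G_{j_0-K}$. By \eqref{e:chi}, $\Ex\Phi=q_j+o(1)$ throughout the group. Sum over the groups, and use \eqref{e:FA} and \eqref{e:nocluster}. Letting $K\to\infty$, then $A\to\infty$, then $\e\downarrow0$, we obtain
\[
\max_{m\le n}\bigg|\beta(1-q_m)-\nu_\chi^{(k)}\sum_{j=1}^mq_j\bigg|=o(n).
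\]
The sequence $\exp(-\nu_\chi^{(k)}m/\beta)$ satisfies the same estimate. Since $n/\beta$ is bounded, Gronwall's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}(b) and Theorem \ref{t:quenched}}
Let $M^{(k)}=\max_{a\le k}\max_t|D^a(t)|$ and $\lambda=T/r^2$. Assume for now that $\lambda$ is bounded and $r=o(T^{2/3})$.

\medskip\noindent\textbf{Step 1: removing the cutoff.} Fix $\delta\in(0,1)$ and put $y=\delta^{-3}$. Call $\chi$ \emph{admissible} if, in addition to the conditions above, it equals $1$ on $[-y,y]$ and vanishes outside $[-(1+\delta)y,(1+\delta)y]$. Choose $\ell$ so that $r=y\ell^{2/3}$. Then $n\to\infty$ and $n/\beta=(1+o(1))y^2\lambda$. Also $\ell\ge\sqrt T$ for large $T$.

Apply \eqref{e:chain} to the intervals $[j\ell,(j+1)\ell]$, with the last one extended to $T$. The probability that some $D^a$ deviates from its linear interpolation by more than $\delta r$ is at most $Cn\ell^{7/3}(\delta r)^{-4}\le C\delta^2\lambda$. Therefore
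\[
\Pr(M^{(k)}\le r)\le q_n\le\Pr\big(M^{(k)}\le(1+2\delta)r\big)+C\delta^2\lambda.
\]
Put $\kappa_\chi=y^2\nu_\chi^{(k)}$. Apply Lemma \ref{l:first}, once with $r$ and once with $r/(1+2\delta)$. This gives
\begin{equation}\label{e:sandwich}
1-e^{-\kappa_\chi\lambda}-o(\lambda)\le\Pr(M^{(k)}>r)\le1-e^{-(1+2\delta)^2\kappa_\chi\lambda}+C\delta^2\lambda+o(\lambda).
\end{equation}

First take $r=T^{3/5}$, so that $\lambda\to0$. By Theorem \ref{t:main}(a), $\kappa_\chi\le C$. Since $\delta$ is arbitrary, \eqref{e:sandwich} shows that $\Pr(M^{(k)}>r)/\lambda$ has a finite limit $\kappa_k$. It also shows that $|\kappa_\chi-\kappa_k|\le C\delta$ for every admissible $\chi$. Returning to general $r$ and letting $\delta\downarrow0$ in \eqref{e:sandwich}, we find
\begin{equation}\label{e:final}
\Pr(M^{(k)}\le r)=e^{-\kappa_k\lambda}+o(\lambda).
\end{equation}

Set $\kappa=\kappa_1$. Powers of an admissible cutoff are admissible, so Lemma \ref{l:first} gives $\kappa_k=\kappa\sum_aw_{k,a}$. The substitution $p=e^E/(1+e^E)$ turns this into
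\begin{equation}\label{e:kappak}
\kappa_k=\kappa\int_0^\infty\Big[1-\Big(1-\frac1{1+\cosh E}\Big)^k\Big]dE.
\end{equation}

\medskip\noindent\textbf{Step 2: $\kappa>0$.} Take $k=1$, $A=2$ and $\ell=T^{9/10}$. By \eqref{e:stein}, \eqref{e:fourth} and \eqref{e:onept},
\[
\beta\,\Ex(\nabla D_j)^2=1,\qquad\beta\,\Ex(\nabla D_j)^4\le C,\qquad\beta\,\Pr(|\nabla D_j|>v)\le Cv^{-1/2}\quad(0<v\le1).
\]
The third bound gives $\beta\,\Ex[(\nabla D_j)^2;|\nabla D_j|\le2\delta]\le C\delta^{3/2}$, which is at most $1/2$ for small $\delta$. The first two bounds and the Cauchy--Schwarz inequality then give $\beta\,\Pr(|\nabla D_j|>2\delta)\ge c$. So the test function $F(e)=\min\{1,(|\nabla e|/\delta-1)^+\}$ has $\nu(F)>0$.

Fix $K$ such that the $\limsup$ in Proposition \ref{p:palm} is below $\nu(F)/2$, and put $r=\frac12\delta\ell^{2/3}$. For the group of $K$ indices starting at $j_0$, let $\Phi_{j_0}$ be the indicator that $|D|\le r$ on $[0,(j_0-K)\ell]$. By Theorem \ref{t:main}(a), $\Ex\Phi_{j_0}\to1$ uniformly in $j_0$.

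If $F(D_j)>0$, then $|D|$ exceeds $r$ by time $j\ell$. So at most two groups contribute to $\sum F(D_j)\Phi_{j_0}$, where the sum runs over all groups and their indices. This sum is thus at most $2K\ind\{M_T>r\}$. Its expectation is at least $(\nu(F)/2-o(1))n/\beta$. Hence $\Pr(M_T>r)\ge cT/r^2$, and \eqref{e:final} gives $\kappa>0$.

\medskip\noindent\textbf{Step 3: conclusion.} When $\lambda$ is bounded, \eqref{e:final} with $k=1$ is Theorem \ref{t:main}(b). When $\lambda\to\infty$, monotonicity in $r$ and $\kappa>0$ give $\Pr(M_T>r)\to1$. The general case follows by passing to subsequences.

For Theorem \ref{t:quenched}, the $k$th moment of $Q^\otimes(M_T\le x\sqrt T)$ is $\Pr(M^{(k)}\le x\sqrt T)$. By \eqref{e:final} it converges to $e^{-\kappa_k/x^2}$. By \eqref{e:kappak} and the exponential formula for Poisson processes, this is the $k$th moment of the product in the theorem. All these variables lie in $[0,1]$, so convergence of moments implies convergence in law.\qed

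\begin{proof}[Proof of Corollary \ref{c:tube}]
We have $\max|V-\bar V|\le\Ex[M_T\mid\xi,V]$. Let $\m E$ be the event that the right side exceeds $r$. By Theorem \ref{t:main}(a),
\[
r\,\Pr(\m E)\le\Ex[M_T;\m E]\le\int_0^\infty\min\{\Pr(\m E),CT/v^2\}\,dv=2\sqrt{CT\,\Pr(\m E)}.
\]
This proves (a). For (b), if both replicas are within $x\sqrt T$ of $\gamma_T$, then $M_T\le2x\sqrt T$. Jensen's inequality and Theorem \ref{t:main}(b) give
\[
\Pr\big(\max|V-\gamma_T|\le x\sqrt T\big)^2\le\Pr\big(M_T\le2x\sqrt T\big)\longrightarrow e^{-\kappa/(4x^2)}.\qedhere
\]
\end{proof}

\end{document}
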